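# Optimal Hessian Integrability for $k$-Hessian Equations with Measurable Right-hand Side

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the equation $\sigma_k(D^2u)=f$ in $\mathbb R^n$, where $2\le k\le n$ and $f$ is a measurable function with $0<a\le f\le b$. We prove that a solution is of class $W^{2,p}$ near each point of strict $k$-convexity whenever $1<p<(\sqrt b+\sqrt a)/(\sqrt b-\sqrt a)$, and that this fails at the endpoint. The optimal exponent therefore depends on neither $k$ nor $n$. For $k=2$ the result holds without any strictness assumption. We obtain the same range of exponents for complex Hessian equations on compact Kähler manifolds of nonnegative bisectional curvature.

## 1. Introduction

In this paper, we determine how integrable the second derivatives of a solution to a Hessian equation must be, when only an upper and a lower bound are known for its right-hand side.

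### 1.1. The $k$-Hessian equation

Let $\sigma_k$ be the $k$-th elementary symmetric function of the eigenvalues of a symmetric matrix, and let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. A smooth function is *admissible* if its Hessian lies in $\Gamma_k$, and *$k$-convex* if its Hessian lies in $\overline{\Gamma}_k$. A continuous function is $k$-convex if it is locally a uniform limit of smooth ones. For $2\le k\le n$ and $0<a<b$, consider
$$\sigma_k(D^2u)=f,\qquad a\le f\le b.\tag{1.1}$$
A *weak solution* is a continuous $k$-convex function whose Hessian measure, in the sense of Trudinger and Wang [25], is $f\,dx$. The case $k=n$ is the Monge–Ampère equation.

### 1.2. The integrability problem

We ask for which $p$ the bounds in (1.1) force $D^2u\in L^p_{loc}$. When $k\geq3$ some hypothesis is necessary, because there are solutions with $f\equiv1$ that belong to no $W^{2,p}$ with $p>1$ [18].

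We use the hypothesis of Pogorelov-type estimates [7]. A function $u$ on a convex domain $\Omega$ is *strictly $k$-convex at $x_0$* if there are an open set $U\Subset\Omega$ containing $x_0$, and a smooth $k$-convex function $W$ near $\overline U$, such that $W(x_0)>u(x_0)$ and $W\le u$ on $\partial U$. We show that under this hypothesis the threshold is
$$p_*:=\frac{\sqrt b+\sqrt a}{\sqrt b-\sqrt a}.$$
The precise statements are in Section 2.2.

### 1.3. Related works and our approach

For $k=n$, Caffarelli [2] proved $W^{2,p}$ estimates for all finite $p$ when $f$ is continuous. Wang [27] showed that no fixed $p>1$ works for all ratios $b/a$. De Philippis and Figalli [9] obtained $W^{2,1}$ regularity under (1.1), which was improved to $W^{2,1+\varepsilon}$ in [10, 21]. The optimal exponent, with a weak-type endpoint estimate, was recently found by Lu, Yan, Yu and Zhou [14] in the plane and by Liu and Lu [13] in all dimensions. For the complex Monge–Ampère equation with $f$ close to a constant, see [8].

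For $k=2$, Lyu proved interior $W^{2,p}$ regularity for continuous $f$ [15], and $W^{2,1+\varepsilon}$ estimates under (1.1) for some $\varepsilon>0$ [16]. For $3\le k<n$ see [17], and for gradient estimates see [11]. To our knowledge, the optimal exponent was not known for any $2\le k<n$.

Our proof uses neither sections nor covering lemmas. We take the solution as the initial value of a parabolic equation $u_t=G(\log\sigma_k(D^2u))$, and we follow an integral of $(\Delta u)^p$ weighted by a function of $\sigma_k(D^2u)$. For a suitable pair of weight and speed, the principal part of its time derivative is a sum of squares. Such a pair exists for every $p<p_*$.

Several ingredients have precedents. Bellman functions were combined with the heat flow to obtain sharp $L^p$ bounds by Nazarov and Volberg [19]. Weighted integrals of the Laplacian appear in the work of Chen and He [6] and of Chen and Cheng [5]. Monge–Ampère flows with non-concave speed were solved by Picard and Zhang [20], whose scheme we follow in Lemma 3.2.

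### 1.4. Difficulties arising from the lack of convexity

For $k=n$ and constant $f$, the function $\log\Delta u$ is a subsolution of the linearized equation. This property is not available for general $k$. The sum of squares does not need it, but a cut-off function produces errors that do. Following Chou and Wang [7], we divide the eigendirections into two groups. In one group the errors are absorbed by a gradient weight. In the other we recover the missing inequality, up to a term controlled by a separate energy estimate.

The gradient weight brings a second difficulty, since $k$-convex functions need not be Lipschitz. We avoid assuming a gradient bound by proving that $|\nabla u|\lesssim t^{-\vartheta}$ along the flow for every $\vartheta>0$, and by letting the weight depend on time.

## 2. A Parabolic Deformation of the Equation

### 2.1. Notation and algebraic facts

For an admissible function $u$, set
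$$h=\Delta u,\qquad A^{ij}=\frac{\partial\log\sigma_k}{\partial u_{ij}},\qquad L=A^{ij}\partial_{ij},\qquad |\xi|_u^2=A^{ij}\xi_i\xi_j.$$
Unless stated otherwise, pointwise computations are made in a frame in which $D^2u=\operatorname{diag}(\lambda_i)$. Then $A=\operatorname{diag}(A_i)$, and we write
$$c_i=\frac1{hA_i},\qquad \mathcal T=\sum_iA_i,\qquad \mathcal S=\sum_iA_i\lambda_i^2,\qquad B_{ij}=\frac{\sigma_{k-2}(\lambda|ij)}{\sigma_k(\lambda)}\quad(i\ne j).$$
Here $(\lambda|ij)$ is $\lambda$ with the indicated entries removed. Let $\mathcal N(M)=-D^2(\log\sigma_k)[M,M]$, evaluated at $D^2u$.

The following facts are standard; see [4, 7, 28].

- **(A1)** The matrix $\sigma_kA$ is positive definite and divergence-free. Moreover $Lu=k$, $|D^2u|\le h$, and $LW\ge0$ for every smooth $k$-convex $W$.
- **(A2)** The function $\log(\sigma_k/\sigma_1)$ is increasing and concave on $\Gamma_k$.
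- **(A3)** We have $B_{ij}>0$, $A_i-A_j=(\lambda_j-\lambda_i)B_{ij}$, and $\mathcal N(M)=\mathcal N(\operatorname{diag}M)+\sum_{i\ne j}B_{ij}M_{ij}^2$.
- **(A4)** We have $h\ge c\,\sigma_k^{1/k}$ and $c\,\sigma_k^{-1/k}\le\mathcal T\le Ch^{k-1}/\sigma_k$. If $u_{ee}\le0$ for a unit vector $e$, then $|e|_u^2\ge c\,\mathcal T$.

By (A2),
$$0<c_i\le1,\qquad |\xi|^2\le h|\xi|_u^2,\qquad \mathcal S\ge \frac hn,\qquad \mathcal N(M)\ge\frac{(\operatorname{tr}M)^2}{h^2}.\tag{2.1}$$
Differentiating $\log\sigma_k(D^2u)$ twice gives
$$Lu_e=(\log\sigma_k)_e,\qquad Lu_{ee}=(\log\sigma_k)_{ee}+\mathcal N(D^2u_e).\tag{2.2}$$
In particular,
$$Lh\ge\Delta\log\sigma_k+h^{-2}|\nabla h|^2.\tag{2.3}$$

### 2.2. Main results

**Theorem 2.1.** *Let $2\le k\le n$ and $1<p<p_*$. Let $u$ be a bounded weak solution of (1.1) in a bounded convex domain $\Omega$. Let $U\Subset\Omega$ be open, and let $W$ be smooth and $k$-convex near $\overline U$, with $W\le u$ on $\partial U$. Then $u\in W^{2,p}_{loc}(U\cap\{W>u\})$, and*
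$$\int_{U\cap\{W>u\}}(W-u)^{\beta p}\,|D^2u|^p\,dx\le C.\tag{2.4}$$
*Here $\beta$ depends only on $n,k,p,a,b$. The constant $C$ depends in addition on $\|u\|_{L^\infty(\Omega)}$, $\|W\|_{C^1(\overline U)}$, $\operatorname{dist}(U,\partial\Omega)$ and $\operatorname{diam}\Omega$.*

*Remark 2.1.* For $k=n$ and affine $W$, this gives another proof of the strong-type estimates in [13, 14]. We do not address the weak-type estimate at $p=p_*$.

In two situations strict $k$-convexity is automatic.

**Corollary 2.2.** *A weak solution of (1.1) in $\Omega$ belongs to $W^{2,p}_{loc}(\Omega)$ for all $1<p<p_*$ in each of the following cases:*

1. *$k=2$, and $\Omega$ is any open set;*
2. *$2\le k\le n$, $\Omega$ is bounded, smooth and uniformly convex, and $u\in C(\overline\Omega)$ has smooth boundary values.*

The range in Theorem 2.1 cannot be enlarged.

**Theorem 2.3.** *For all $2\le k\le n$ and $0<a<b$, there is a weak solution of (1.1) in $\mathbb R^n$ which is strictly $k$-convex at every point and does not belong to $W^{2,p_*}_{loc}$.*

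The method also applies to complex Hessian equations.

**Theorem 2.4.** *Let $(\mathcal M,\omega)$ be a compact connected Kähler manifold of complex dimension $n$ with nonnegative bisectional curvature, and let $2\le k\le n$. Suppose $u$ is smooth, and the eigenvalues of $\omega_u=\omega+\sqrt{-1}\,\partial\bar\partial u$ with respect to $\omega$ lie in $\Gamma_k$ and satisfy $a\le\sigma_k\le b$. Then for $1<p<p_*$,*
$$\int_{\mathcal M}(\operatorname{tr}_\omega\omega_u)^p\,\omega^n\le C(p,b/a)\,n^p\int_{\mathcal M}\omega^n.$$

### 2.3. The flow and scheme of the proof

In Sections 3–6 we multiply $u$ and $W$ by a constant so that $ab=1$. Put $\mathcal J=[\log a,\log b]$. We consider
$$u_t=G(F),\qquad F:=\log\sigma_k(D^2u)-F_0(x),\qquad g:=G'>0.\tag{2.5}$$
The smooth function $F_0$ vanishes in the region where estimates are made. It only serves to keep $F$ in $\mathcal J$ elsewhere. With $\mathcal L=\partial_t-gL$, we have
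$$F_t=L\,G(F),\qquad h_t=\Delta\, G(F),\qquad \mathcal Lu_t=0.\tag{2.6}$$

The proof of Theorem 2.1 runs as follows.

1. We choose a weight $V$ and a speed $G$ for which $\int V(F)h^p$ would be nondecreasing in the absence of a cut-off.
2. We extend a smooth solution periodically and solve (2.5) from it.
3. We insert a cut-off whose support becomes empty at a fixed time $T$. The resulting integral $\mathcal I(t)$ satisfies $\mathcal I'\ge-Ct^{-1/2}$.
4. Since $\mathcal I(T)=0$, this bounds $\mathcal I(0)$, which controls the left side of (2.4).

### 2.4. Organization of the paper

Section 3 introduces $V$ and $G$, solves the flow, and derives the basic identity. Sections 4 and 5 estimate first and third derivatives. Theorem 2.1 and Corollary 2.2 are proved in Section 6, Theorem 2.3 in Section 7, and Theorem 2.4 in Section 8. The periodic extension is constructed in Appendix A.

## 3. The Weight and the Flow

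### 3.1. Choice of the weight

Set $\kappa=(p+1)/(p-1)$. Since $ab=1$, the condition $p<p_*$ says exactly that $[a,b]\subset(\kappa^{-1},\kappa)$.

**Lemma 3.1.** *There is a smooth function $V>0$ near $\mathcal J$ such that*
$$P_0:=-(V''-V')>0,\qquad P_1:=-\big(V''+(2p-1)V'+p(p-1)V\big)>0.$$

*Proof.* In the variable $s=e^F$, the conditions say that $V$ and $s^pV$ have negative second derivatives. Define
$$V_0(s)=\begin{cases}s^{-p}(\kappa s-1),& s\le1,\\ \kappa-s,& s\ge1.\end{cases}$$
This function is positive on $(\kappa^{-1},\kappa)$. Using $\kappa(p-1)=p+1$, we find that it is $C^2$, with
$$\frac{d^2V_0}{ds^2}=-p(p+1)s^{-p-2}(1-s)_+,\qquad \frac{d^2(s^pV_0)}{ds^2}=-p(p+1)s^{p-2}(s-1)_+.$$
For small $\varepsilon>0$, the function $V_0-\varepsilon s^2$ is positive and satisfies both conditions strictly near $[a,b]$. We take for $V$ a smooth approximation of it in $C^2$. ∎

From now on, we fix
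$$g=e^FV^{\kappa-1},\qquad G(F)=\int_0^Fg,\qquad Z=\frac p\kappa\,e^FV^\kappa.$$
These choices give
$$Z'-Z=pgV',\qquad pgV=\kappa Z.\tag{3.1}$$

### 3.2. Long-time existence

**Lemma 3.2.** *Let $u_0$ be an admissible function which is the sum of a quadratic polynomial and a smooth periodic function. Let $F_0$ be smooth with the same periods, and suppose $F\in\mathcal J$ at $t=0$. Then (2.5) has a smooth admissible solution for all $t\ge0$, with $u-u_0$ periodic and $F\in\mathcal J$. If $F_0$ is constant, then $h$ is bounded uniformly in time.*

*Proof.* The equation is parabolic at $u_0$, so a solution exists for a short time. By (2.6) and the maximum principle, $F$ remains in $\mathcal J$. Hence $\sigma_k$ stays between positive constants, and $h\ge c$.

We next bound $h$ from above. Let $\gamma=g'/g=1+\frac2{p-1}\nu$, where $\nu=V'/V$. The inequality $P_1>0$ reads $\nu'<-(\nu+p)(\nu+p-1)$. Where $\gamma\ge0$ we have $\nu\ge-\frac{p-1}2$, and thus $\gamma'<-\frac{p+1}2<-1$. Therefore
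$$q:=-\min\{1,\max\{\gamma,0\}\}$$
is Lipschitz and piecewise smooth. On each of the sets $\{\gamma\geq1\}$, $\{0\le\gamma\le1\}$ and $\{\gamma\le0\}$, it satisfies
$$q'\ge\max\{q(\gamma+q),\ \gamma(1+q)\}.\tag{3.2}$$

Let $\chi'=q$ and $\Theta=\log h+\chi(F)$. By (2.3) and (2.6),
$$\mathcal L\log h\le g\sum_iA_i\big[c_i\gamma F_i^2+(1-c_i)(\log h)_i^2\big]-\frac{g\Delta F_0}{h},\qquad \mathcal L\chi(F)=g(q\gamma-q')|\nabla F|_u^2.$$
At a spatial maximum of $\Theta$ we have $\nabla\log h=-q\nabla F$. So by (3.2),
$$\Theta_t\le g\sum_iA_iF_i^2\big[c_i\gamma(1+q)+(1-c_i)q(\gamma+q)-q'\big]+C\|\Delta F_0\|_\infty\le C\|\Delta F_0\|_\infty.$$
If $F$ is at a corner of $q$ there, we replace $\chi$ by a quadratic touching it from below. Its second derivative can be taken arbitrarily close to the smaller one-sided value of $q'$, so the same bound holds. Thus $h$ is bounded on finite time intervals, and uniformly if $F_0$ is constant.

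It follows that on finite time intervals $D^2u$ stays in a compact subset of $\Gamma_k$. The Krylov–Safonov estimate applied to $\mathcal Lu_t=0$ makes $F$ Hölder continuous. At each time, the $C^{2,\alpha}$ estimate for concave elliptic equations [3] then applies to $\log\sigma_k(D^2u)=F+F_0$. Interpolating with the bound on $u_t$ shows that $D^2u$ is also Hölder continuous in time. Schauder estimates bound all higher derivatives, so the solution can be continued. ∎

### 3.3. The basic identity

Consider a solution of (2.5) in a region where $F_0=0$. Let $H=he^\psi$, where $\psi(x,t)$ is smooth on the set where $e^{\psi}>0$. We assume that $e^{p\psi}$ vanishes at the boundary of that set to sufficiently high order to integrate by parts. Write
$$X_i=\sqrt{A_i}\,F_i,\qquad Y_i=\sqrt{A_i}\,(\log H)_i,\qquad E_i=\sqrt{A_i}\,\psi_i,$$
and define $R$ by
$$L\log H=\frac{\Delta F}h-\sum_i(1-c_i)Y_i^2+R.\tag{3.3}$$
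By (2.3), $R\ge0$ when $\psi=0$.

**Proposition 3.3.** *The integral $\mathcal I(t)=\int V(F)H^p\,dx$ satisfies $\mathcal I'=\int H^p\mathcal D\,dx$, where*
$$\mathcal D=\sum_iQ_i+ZR+pV\psi_t-(\kappa+1)Z\,\frac{\nabla F\cdot\nabla\psi}h,\tag{3.4}$$
$$Q_i=(1-c_i)\big[gP_0X_i^2+(p-1)ZY_i^2\big]+c_i\big[gP_1X_i^2+pZ(X_i-Y_i)^2\big].\tag{3.5}$$
*In particular, $Q_i\ge c_*(X_i^2+Y_i^2)$ with $c_*=c_*(p,a,b)>0$.*

*Proof.* By (2.6),
$$\mathcal I'=\int H^p\Big[V'\,LG(F)+pV\,\frac{\Delta G(F)}h+pV\psi_t\Big].$$
Since $e^FA$ is divergence-free,
$$\int H^pV'\,LG(F)=-\int H^pg\big[(V''-V')|X|^2+pV'X\cdot Y\big],$$
and
$$0=\int H^p\big[Z\,L\log H+(Z'-Z)X\cdot Y+pZ|Y|^2\big].\tag{3.6}$$
Moreover $H^p/h=H^{p-1}e^\psi$. So for any smooth functions $P$ and $\Phi$ of $F$,
$$\int H^pP\,\frac{\Delta\Phi}h=-\int H^p\Phi'\sum_ic_i\big[P'X_i^2+(p-1)PX_iY_i+PX_iE_i\big].\tag{3.7}$$

We insert (3.3) into (3.6) and add the result to $\mathcal I'$. We then apply (3.7) with $(P,\Phi)=(pV,G)$ and with $(P,\Phi)=(Z,F)$. This yields (3.4) with
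$$\begin{aligned}Q_i={}&gP_0X_i^2+(Z'-Z-pgV')X_iY_i+(p-1)ZY_i^2\\&+c_i\big[-(pgV'+Z')X_i^2-(p-1)(pgV+Z)X_iY_i+ZY_i^2\big].\end{aligned}$$
By (3.1), the first mixed term vanishes, $(p-1)(pgV+Z)=2pZ$, and
$$gP_0-pgV'-Z'=gP_1+p(p-1)gV-Z=gP_1+pZ.$$
This proves (3.5). Both brackets in (3.5) are positive definite, and $0<c_i\le1$. ∎

## 4. Gradient Estimates along the Flow

The first lemma adapts the elliptic argument of [7, 24]. Constants in it depend only on $n,k,p,a,b$.

**Lemma 4.1.** *Let $u$ solve (2.5) in $B_r(x_0)\times[0,r^2]$, with $F_0=0$, $F\in\mathcal J$ and $u(\cdot,0)=u_0$. Then*
$$|\nabla u(x_0,r^2)|\le Cr^{-1}\big(\operatorname{osc}_{B_r(x_0)}u_0+r^2\big).$$

*Proof.* By scaling, let $x_0=0$ and $r=1$. Since $|u_t|\le C$, we may assume $0\le u\le m$, where $1\le m\le C(\operatorname{osc}u_0+1)$. Put
$$\tau=t-|x|^2,\qquad \phi(u)=-\tfrac13\log(2m-u).$$
Then $\frac1{6m}\le\phi'\le\frac1{3m}$ and $\phi''=3\phi'^2$.

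Maximize $\tau e^{\phi(u)}u_e$ over $\{\tau\ge0,\ t\le1\}$ and over unit vectors $e$. We may suppose the maximum is positive. At the maximum point $\nabla u=u_e\,e$ and
$$\nabla\log u_e=-\phi'\nabla u-\nabla\log\tau.\tag{4.1}$$
Since $\mathcal Lu_e=0$, we also have there
$$0\le g|\nabla\log u_e|_u^2+\phi'\mathcal Lu-g\phi''|\nabla u|_u^2+\frac{\mathcal L\tau}\tau+g|\nabla\log\tau|_u^2.$$
Here $|\mathcal Lu|\le C$, $\mathcal L\tau=1+2g\mathcal T$ and $\mathcal T\ge c$. Using (4.1), we obtain
$$\phi'^2u_e^2\,|e|_u^2\le C\mathcal T\tau^{-2}.$$
If $\tau u_e\ge12m$, then (4.1) gives $u_{ee}\le0$, so $|e|_u^2\ge c\mathcal T$ by (A4). In all cases $\tau u_e\le Cm$ at the maximum point. The oscillation of $\phi$ is bounded and $\tau(0,1)=1$, so the lemma follows. ∎

**Lemma 4.2.** *Suppose the hypotheses of Lemma 4.1 hold with $r=r_0\le1$. Then for every $\vartheta\in(0,\frac12)$,*
$$|\nabla u(x_0,t)|\le Ct^{-\vartheta}\qquad\text{for }0<t\le r_0^2,$$
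*where $C$ depends also on $\vartheta$, $r_0$ and $\operatorname{osc}_{B_{r_0}(x_0)}u_0$.*

*Proof.* Let $m(r)=\operatorname{osc}_{B_r(x_0)}u_0+r^2$. Lemma 4.1 gives $|\nabla u(\cdot,r^2/4)|\le Cm(r)/r$ in $B_{r/2}(x_0)$. Since $|u(\cdot,r^2/4)-u_0|\le Cr^2$, it follows that
$$m(\theta r)\le C\theta\,m(r)+Cr^2\qquad\text{for }\theta\le\tfrac12,\ r\le r_0.$$
Fix $\theta$ with $C\theta\le\theta^{1-2\vartheta}$. Iteration gives $m(r)\le Cr^{1-2\vartheta}$. We conclude by applying Lemma 4.1 with $r=\sqrt t$. ∎

## 5. Estimates for Third Derivatives

In this section time is fixed, and $F=\log\sigma_k(D^2u)\in\mathcal J$.

### 5.1. Preliminaries

For each index $i$, let
$$N_i=\frac1h\Big[\mathcal N\big(\operatorname{diag}(u_{11i},\dots,u_{nni})\big)+2\sum_{j\ne i}B_{ij}u_{jji}^2\Big].$$
By (A3) and (2.1),
$$\frac1h\sum_i\mathcal N(D^2u_i)\ge\sum_iN_i,\qquad N_i\ge c_iA_i(\log h)_i^2.\tag{5.1}$$

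We also need the convex function $\varphi(s)=\frac12\big(s+\sqrt{1+s^2}\big)$. It satisfies $0<\varphi'<1$ and $\varphi''=\frac12(1+s^2)^{-3/2}$. Let $\varphi_{jl}>0$ be the divided difference of $\varphi'$ at $\lambda_j,\lambda_l$, understood as $\varphi''(\lambda_j)$ when they coincide. Set
$$\mathcal C_i=A_i\sum_{j,l}\varphi_{jl}u_{jli}^2,\qquad \mathcal C=\sum_i\mathcal C_i.$$

We claim that
$$\varphi_{jl}\le CA_l.\tag{5.2}$$
Considering separately whether or not $|\lambda_j-\lambda_l|\ge\frac12(1+|\lambda_l|)$, we find $\varphi_{jl}\le C(1+|\lambda_l|)^{-1}$. It remains to show $A_l^{-1}\le C(1+|\lambda_l|)$. Write $A_l^{-1}=\lambda_l+r$, with $r=\sigma_k(\lambda|l)/\sigma_{k-1}(\lambda|l)$. If $A_l^{-1}>2|\lambda_l|$, then $r>\frac12A_l^{-1}>0$. Maclaurin's inequality gives $r^{k-1}\le C\sigma_{k-1}(\lambda|l)=C\sigma_kA_l$, and hence $A_l^{-1}\le C$. This proves (5.2).

### 5.2. A pointwise inequality

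In directions where $A_i$ is large, the second inequality in (5.1) can be improved.

**Lemma 5.1.** *For each $\delta>0$ there is $C_1=C_1(n,\delta)$ with the following property. If $\rho\ge1$, $h\ge C_1\rho^3$ and $A_i\rho^2>\mathcal S$, then*
$$N_i+\delta\,\frac{\mathcal C_i}h\ge\frac32A_i(\log h)_i^2.$$

*Proof.* The hypothesis implies $|\lambda_i|<\rho$. Let $\Lambda=\{j:|\lambda_j|\ge10\rho\}$, and write $h_i=s_1+s_2$ with
$$s_1=\sum_{j\in\Lambda}u_{jji},\qquad s_2=\sum_{j\notin\Lambda}u_{jji}.$$

For $j\in\Lambda$ we have $A_j\le\mathcal S/\lambda_j^2<A_i/100$. By (A3), $\lambda_j>\lambda_i$. Hence $\lambda_j\ge10\rho$, and
$$B_{ij}=\frac{A_i-A_j}{\lambda_j-\lambda_i}\ge\frac{0.9\,A_i}{\lambda_j}.$$
For $C_1\ge200n$ we have $\sum_{j\in\Lambda}\lambda_j\le h+10n\rho\le1.05\,h$. The Cauchy–Schwarz inequality then gives $N_i\ge1.7\,A_is_1^2/h^2$.

For $j\notin\Lambda$ we have $\varphi''(\lambda_j)\ge c\rho^{-3}$. Thus $\delta\,\mathcal C_i/h\ge15A_is_2^2/h^2$ if $C_1$ is large. Finally, $1.7s_1^2+15s_2^2\ge\frac32(s_1+s_2)^2$. ∎

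### 5.3. An energy estimate

**Lemma 5.2.** *With the notation of Section 3.3,*
$$\int H^p\,\frac{\mathcal C}h\le C\int H^p\big(|X|^2+|E|^2\big),$$
*where $C$ depends only on $n,k,p,a,b$.*

*Proof.* Let $\Psi=\operatorname{tr}\varphi(D^2u)$ and $(\Psi^{jl})=\varphi'(D^2u)$. Then $h\le\Psi\le Ch$, and the eigenvalues of $(\Psi^{jl})$ lie in $(0,1)$. In a diagonalizing frame, $\partial_i\Psi^{jl}=\varphi_{jl}u_{jli}$. By (2.2),
$$L\Psi\ge\Psi^{jl}F_{jl}+\mathcal C.$$

Multiply by $\varpi=e^F\Psi^{p-1}e^{p\psi}$, which is comparable to $H^p/h$, and integrate by parts on both sides. With $\ell=|\nabla\log\Psi|_u$, we get from (2.1) that
$$\int\varpi\big[\mathcal C+(p-1)\Psi\ell^2\big]\le\int\varpi\Big[p\Psi\ell|E|+h|X|\big(|X|+(p-1)\ell+p|E|\big)+\sum_{j,l}\varphi_{jl}|F_j||u_{jll}|\Big].$$
By (5.2), the last sum is at most
$$\frac12\sum_{j,l}A_l\varphi_{jl}u_{jll}^2+\frac12\sum_{j,l}\frac{\varphi_{jl}}{A_l}F_j^2\le\frac12\mathcal C+Ch|X|^2.$$
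The terms containing $\ell$ are absorbed by Young's inequality. ∎

## 6. Interior Regularity

### 6.1. Proof of Theorem 2.1

We assume in Steps 1–4 that the solution is smooth, and we denote it by $u_0$.

**Step 1 (Setup).** Let $r_0=\min\{1,\frac12\operatorname{dist}(U,\partial\Omega)\}$ and $T=r_0^2$. Let $\mathcal K\subset\Omega$ be a compact convex set containing the $r_0$-neighborhood of $U$. By Lemma A.1 and Lemma 3.2, there is a global solution $u$ of (2.5) with $F\in\mathcal J$, such that $u(\cdot,0)=u_0$ and $F_0=0$ on $\mathcal K$. Nothing else about the extension will be used.

Define
$$\eta=\frac{W-u-Kt}K,\qquad K=1+\max_{\mathcal J}|G|+T^{-1}\|W-u_0\|_{L^\infty(U)}.$$
Then $\eta\le1$, $|\eta_t|\le2$, and $L\eta\ge-k$ by (A1). Also $\eta\le0$ on $\partial U\times[0,T]$ and on $U\times\{T\}$.

Put $N=3(k+1+p)$. By Lemma 4.2, on $U\times(0,T]$,
$$1+|\nabla u|+|\nabla\eta|\le M(t):=Ct^{-1/(4N)}.$$
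For $\varepsilon\in(0,\frac14)$ to be chosen, set
$$\beta=\max\Big\{\frac4\varepsilon,N\Big\},\qquad \mu(t)=\frac{\varepsilon^2}{M(t)^2},\qquad \psi=\beta\log\eta+\frac\mu2|\nabla u|^2,\qquad \rho=\frac\beta{\mu\eta}\ge1.$$
We apply Proposition 3.3 on $U\cap\{\eta>0\}$. The function $\mathcal I$ is continuous on $[0,T]$, with $\mu(0)=0$ and $\mathcal I(T)=0$.

**Step 2 (Terms produced by the weight).** First,
$$|\nabla\psi|\le\varepsilon\sqrt\mu\,(\rho+h),\qquad E_i^2\le2\varepsilon^2\mu A_i(\rho^2+\lambda_i^2).\tag{6.1}$$
By (2.2), $L(\frac12|\nabla u|^2)=\mathcal S+\nabla u\cdot\nabla F$. By (2.1), $\mu|\nabla u\cdot\nabla F|\le\varepsilon\sqrt{\mu h}\,|X|$. We also have $|\beta\nabla\log\eta|_u^2\le2|E|^2+2\varepsilon^2\mu\mathcal S$ and $\mu'\ge0$. Therefore
$$\begin{aligned}L\psi&\ge\mu\mathcal S-k\mu\rho-\frac\varepsilon2\big(|E|^2+\varepsilon^2\mu\mathcal S\big)-\varepsilon\sqrt{\mu h}\,|X|,\\ \psi_t&\ge-2\mu\rho-C\varepsilon\sqrt{\mu h}\,|X|.\end{aligned}\tag{6.2}$$

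Note that $\sqrt{A_i}(\log h)_i=Y_i-E_i$. So (2.2), (3.3) and (5.1) give
$$R\ge L\psi+\sum_iR_i,\qquad R_i:=N_i-(Y_i-E_i)^2+(1-c_i)Y_i^2,$$
and for every $i$,
$$R_i\ge(1-c_i)(2Y_iE_i-E_i^2)\ge-\varepsilon Y_i^2-\frac2\varepsilon E_i^2.\tag{6.3}$$

**Step 3 (Lower bound for $\mathcal D$).** Let $\delta>0$, and let $C_1\geq1$ be at least the constant of Lemma 5.1. We distinguish two cases.

*Case 1: $h\ge C_1\rho^3$.* If $A_i\rho^2\le\mathcal S$, then $E_i^2\le4\varepsilon^2\mu\mathcal S$ by (6.1). Hence (6.3) gives
$$R_i\ge\varepsilon E_i^2-2\varepsilon Y_i^2-12\varepsilon\mu\mathcal S.$$
If $A_i\rho^2>\mathcal S$, then Lemma 5.1 gives
$$R_i\ge\frac12(Y_i-E_i)^2-\delta\frac{\mathcal C_i}h\ge\varepsilon E_i^2-2\varepsilon Y_i^2-\delta\frac{\mathcal C_i}h.$$
By (6.1), $|\nabla F\cdot\nabla\psi|/h\le2\varepsilon\sqrt{\mu h}\,|X|$. By (2.1), $\sqrt{\mu h}\,|X|\le n\mu\mathcal S+|X|^2$. Combining these with (3.4) and (6.2), we obtain
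$$\mathcal D\ge(c_*-C\varepsilon)\big(|X|^2+|Y|^2\big)+Z\Big[\frac\varepsilon2|E|^2+(1-C\varepsilon)\mu\mathcal S-\delta\frac{\mathcal C}h\Big]-C\mu\rho,$$
where $C$ depends only on $n,k,p,a,b$.

We now fix $\varepsilon$ small in terms of these quantities, which also fixes $\beta$. Since $\mathcal S\ge h/n\ge C_1\rho/n$, the last term is absorbed once $C_1$ is large. Thus
$$\mathcal D\ge c\big(|X|^2+|E|^2\big)-C\delta\,\frac{\mathcal C}h,\tag{6.4}$$
with $c$ and $C$ independent of $\delta$.

*Case 2: $h<C_1\rho^3$.* By (A4) and (6.1), $|E|^2\le\mathcal T|\nabla\psi|^2\le C\rho^{3k+3}$. We use (6.2), the bound (6.3) for every $i$, and $|\nabla F\cdot\nabla\psi|/h\le|X||E|$. Young's inequality gives
$$\mathcal D\ge c\big(|X|^2+|E|^2\big)-C_\delta\,\rho^{3k+3}.\tag{6.5}$$
Since $\beta p\ge N$ and $\eta\le1$, in this case we also have
$$H^p\rho^{3k+3}\le C_\delta\,\rho^N\eta^{\beta p}\le C_\delta M(t)^{2N}\le C_\delta\, t^{-1/2}.\tag{6.6}$$

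**Step 4 (Integration in time).** By (6.4)–(6.6) and Lemma 5.2,
$$\mathcal I'(t)\ge(c-C\delta)\int H^p\big(|X|^2+|E|^2\big)-C_\delta\,t^{-1/2}.$$
We fix $\delta$ with $C\delta\le c$. Then $\mathcal I(0)\le\mathcal I(T)+C=C$. Since $V\ge c$ and $|D^2u_0|\le\Delta u_0$, this proves (2.4) for smooth solutions.

**Step 5 (Weak solutions).** Let $u$ now be a weak solution of (1.1). Choose a smooth uniformly convex domain $\Omega_1$ with $U\Subset\Omega_1\Subset\Omega$ and $\operatorname{dist}(U,\partial\Omega_1)\ge\frac12\operatorname{dist}(U,\partial\Omega)$. Take smooth $f_j\in[a,b]$ converging to $f$ almost everywhere, and smooth boundary data converging uniformly to $u|_{\partial\Omega_1}$.

By [4], the corresponding Dirichlet problems have smooth admissible solutions $u_j$. The Aleksandrov maximum principle gives
$$\|u_i-u_j\|_{L^\infty(\Omega_1)}\le\|u_i-u_j\|_{L^\infty(\partial\Omega_1)}+C\big\|f_i^{1/k}-f_j^{1/k}\big\|_{L^n(\Omega_1)};$$
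see [24]. Hessian measures are weakly continuous under uniform convergence and obey the comparison principle [25]. Hence $u_j\to u$ uniformly. We apply (2.4) to $u_j$ and $W-\|u_j-u\|_\infty$, and conclude by weak lower semicontinuity. ∎

### 6.2. Proof of Corollary 2.2

Fix $x_0\in\Omega$. In case 1, let $\Omega'\Subset\Omega$ be a ball centered at $x_0$. In case 2, let $\Omega'=\Omega$. Let $v\in C(\overline{\Omega'})$ be the weak solution of $\sigma_k(D^2v)=a/2$ with $v=u$ on $\partial\Omega'$.

The function $v$ is smooth in $\Omega'$. In case 2 this is [4]. In case 1 it is the interior regularity of the quadratic Hessian equation. Indeed, weak solutions with continuous positive right-hand side are in $W^{2,q}_{loc}$ for all finite $q$ [15]. So $v\in C^{1,1}_{loc}$ by [26], and $v$ is smooth by the Evans–Krylov theorem. For $n=3,4$, see the earlier works [29, 22].

By comparison, $v\ge u$. On a small ball $B_r(x_0)$, and for small $\varepsilon>0$, the function $v+\varepsilon(|x-x_0|^2-r^2)$ still satisfies $\sigma_k\le a$. A second comparison gives $v(x_0)>u(x_0)$.

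Put $W=v-\frac12(v-u)(x_0)$. Then $W(x_0)>u(x_0)$, and $W<u$ near $\partial\Omega'$. Theorem 2.1 applies with a sufficiently large $U\Subset\Omega'$. ∎

## 7. Optimality of the Exponent

For $k=n$, examples at the endpoint are given in [13, 14]. We include a short planar construction by lamination, a technique used for related problems in [1], and then add variables.

*Proof of Theorem 2.3.* Let $p=p_*$.

**Step 1 (A relaxed problem).** Let $\mathcal U$ be the set of positive definite $2\times2$ matrices with determinant in $(a,b)$, and let $Q$ be the unit square. For $M\in\mathcal U$, define
$$\Phi(M)=\sup\Big\{\int_Q(M_{11}+\phi_{11})^p:\ \phi\in C_c^\infty(Q),\ M+D^2\phi\in\mathcal U\text{ in }Q\Big\}.$$
Any bounded open set can be almost filled by finitely many disjoint scaled copies of any other. So $Q$ may be replaced by any such set, with the integral replaced by the average. A diagonal change of variables of determinant one then gives
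$$\Phi(\operatorname{diag}(s,t))=s^p\,y(st),\qquad y:(a,b)\to[1,\infty].$$

We claim that $\Phi$ is concave in each diagonal entry. Let $M=(1-\theta)M_0+\theta M_1$, where $M_0,M_1\in\mathcal U$ are diagonal and differ only in the $i$-th entry. Choose a smooth periodic $\zeta$ such that $M+\zeta''e_i\otimes e_i$ lies in $[M_0,M_1]$, and equals $M_0$ and $M_1$ on open sets of density close to $1-\theta$ and $\theta$. Let
$$\phi=j^{-2}\chi(x)\zeta(jx_i),$$
where $0\le\chi\le1$ is a cut-off equal to $1$ on most of $Q$. Then $M+D^2\phi$ is within $O(1/j)$ of the segment, so it lies in $\mathcal U$ for large $j$. Inserting competitors for $\Phi(M_0)$ and $\Phi(M_1)$ in the open sets where it equals $M_0$ and $M_1$ proves the claim.

**Step 2 ($\Phi$ is infinite).** By Step 1, both $y(s)$ and $z(s)=s^py(s)$ are concave. Hence $y$ is either identically infinite or finite everywhere. Suppose it is finite, and let $s_0=\sqrt{ab}$. Since $y\ge1$ and $z\ge a^p$, the right derivatives at $s_0$ satisfy
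$$\frac{y'}y>-\frac1{b-s_0},\qquad\frac{z'}z<\frac1{s_0-a}.$$
Consequently,
$$p=s_0\Big(\frac{z'}z-\frac{y'}y\Big)<\frac{s_0}{s_0-a}+\frac{s_0}{b-s_0}=p_*,$$
which is a contradiction.

**Step 3 (The example).** Let $M=\operatorname{diag}(1,s_0)$, and let $Q_j$ be disjoint squares shrinking to the origin. By Step 2, there are $\phi_j\in C_c^\infty(Q_j)$ with $M+D^2\phi_j\in\mathcal U$ and $\int_{Q_j}(1+\partial_{11}\phi_j)^p\ge1$. Convexity gives $|\phi_j|\le C(\operatorname{diam}Q_j)^2$. Thus
$$v=\tfrac12x\cdot Mx+\sum_j\phi_j$$
is a uniform limit of smooth functions with Hessians in $\mathcal U$. It is strictly convex, because its Hessian is positive definite away from the origin. It is not in $W^{2,p}$ near the origin.

Write $x=(x',x'')\in\mathbb R^k\times\mathbb R^{n-k}$, and set
$$u(x)=v(x_1,x_2)+\tfrac12(x_3^2+\dots+x_k^2).$$
For smooth $v$ one has $\sigma_k(D^2u)=\det D^2v$. So $u$ is a weak solution of (1.1), and it is strictly convex in $x'$.

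It remains to check strict $k$-convexity at a given point, which we translate to $0$. Let $l(x')$ be a supporting affine function there. For large $m$, the function
$$W=l+\varepsilon\big(\tfrac12+m|x'|^2-|x''|^2\big)$$
is $k$-convex, and $W(0)>u(0)$. On the unit sphere, the bracket is negative where $x'$ is small, and $u-l\ge c>0$ elsewhere. Hence $W\le u$ on the sphere for small $\varepsilon$. ∎

## 8. Complex Hessian Equations

*Proof of Theorem 2.4.* We replace $D^2u$ by $\omega_u$, and let $\Delta$ and $L$ be the corresponding complex operators. Thus $h=\operatorname{tr}_\omega\omega_u=n+\Delta u$. We take the constant $F_0=\log\sqrt{ab}$ in (2.5), and use the weight $V$ for the bounds $\sqrt{a/b}$ and $\sqrt{b/a}$.

The operator $e^FL$ has divergence form, because $\omega_u^{k-1}\wedge\omega^{n-k}$ is closed. Commuting covariant derivatives as in [12] gives
$$Lh=\Delta F+\sum_i\mathcal N(\nabla_i\omega_u)+\sum_{i<j}R_{i\bar ij\bar j}(A_j-A_i)(\lambda_i-\lambda_j),$$
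where $\mathcal N$ is extended as a Hermitian form. The curvature term is nonnegative by (A3) and the hypothesis. So (2.3) holds.

The proof of Lemma 3.2 therefore applies, with the $C^{2,\alpha}$ estimate taken from [23]. That estimate requires only a bounded Laplacian and a positive Hölder right-hand side. We obtain a global flow along which $h$ stays between positive constants. These constants may depend on the initial function, and we use them only qualitatively.

Proposition 3.3 holds with $\psi=0$, with products such as $X_iY_i$ replaced by $\operatorname{Re}(X_i\overline{Y_i})$. Since $R\ge0$, it gives
$$\mathcal I'\ge c_*\int h^p|Y|^2\,\omega^n\ge c\int|\nabla h|^2\,\omega^n.$$
As $\mathcal I$ is bounded, $\nabla h\to0$ in $L^2$ along a sequence $t_j\to\infty$. The mean of $h$ is $n$, so $h(\cdot,t_j)\to n$ in $L^p$. Hence
$$(\min V)\int h(\cdot,0)^p\,\omega^n\le\mathcal I(0)\le\lim_{j\to\infty}\mathcal I(t_j)\le(\max V)\,n^p\int\omega^n.$$
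The ratio $\max V/\min V$ depends only on $p$ and $b/a$. ∎

## Appendix A. A Periodic Extension

**Lemma A.1.** *Let $ab=1$, and let $u_0$ be smooth and admissible in a convex domain $\Omega$, with $a\le\sigma_k(D^2u_0)\le b$. Let $\mathcal K\subset\Omega$ be compact and convex. Then there are $\tilde u_0$ and $F_0$ satisfying the hypotheses of Lemma 3.2, with $\tilde u_0=u_0$ and $F_0=0$ on $\mathcal K$.*

*Proof.* Choose a compact convex set $\mathcal K_1\subset\Omega$ containing $\mathcal K$ in its interior, and let $s(e)$ be its support function. Let $\theta$ be smooth, with $\theta=0$ on $(-\infty,0]$ and $\theta''>0$ on $(0,\infty)$. The convex function
$$v(x)=\int_{S^{n-1}}\theta\big(x\cdot e-s(e)\big)\,de$$
vanishes on $\mathcal K_1$ and has positive definite Hessian outside it. Take $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near $\mathcal K_1$. For large $m$, the function $\zeta u_0+mv$ is admissible in $\mathbb R^n$.

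Let $\mathcal K_1\subset B_{r/2}$. For large $m'$, the quadratic $m'(|x|^2-r^2)$ lies strictly below this function on $\mathcal K_1$ and strictly above it near $\partial B_{2r}$. We take their regularized maximum in $B_{2r}$ and continue it by the quadratic. The result is admissible, since $\Gamma_k$ is convex and is preserved by adding nonnegative matrices. It differs from the quadratic by a compactly supported function. Repeating this difference periodically, with a large period, defines $\tilde u_0$.

Finally, let $0\le\zeta_1\le1$ be a cut-off supported in $\mathcal K_1$ and equal to $1$ on $\mathcal K$, extended periodically. Set $F_0=(1-\zeta_1)\log\sigma_k(D^2\tilde u_0)$. Then $F=\zeta_1\log\sigma_k(D^2\tilde u_0)\in\mathcal J$, because $0\in\mathcal J$. ∎
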